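# ON HEILBRONN'S PROBLEM IN HIGHER DIMENSIONS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $H_d(n)$ be the largest number for which some $n$ points of $[0,1]^d$ span no $d$-simplex of smaller volume. For $d\ge3$, the best lower bound since 2003 has been Lefmann's, of order $n^{-d}\log n$. It is proved here that the exponent $-d$ is not the true one in any such dimension: $H_d(n)\ge n^{-d+\eta}$ for all large $n$, where $\eta=(4d)^{-2d}$. The mean number of small simplices is estimated by a sum over hyperplanes, a lattice counterpart of a formula of Grimmett and Janson. The points satisfy congruences adapted from a recent planar construction of OpenAI. They are only $(d+1)$-wise independent, and their dependence, supplied by a code of Yekhanin and Dumer, removes a degeneracy which has no analogue in the plane.

## 1. The problem

Place $n$ points in the cube $[0,1]^d$, and record the least volume of the $\binom n{d+1}$ simplices which they span. Heilbronn's problem is to estimate the greatest possible value $H_d(n)$ of this quantity. In the plane, Erdős (see [13]) showed that $H_2(n)\gg n^{-2}$, and Komlós, Pintz, and Szemerédi [10] gained a factor $\log n$. A recent preprint of OpenAI [12] gains a small power of $n$. From above, $H_2(n)\le n^{-7/6+o(1)}$, see [4].

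For $d\ge3$, Barequet [2] proved that $H_d(n)\gg n^{-d}$, and Lefmann [11] that $H_d(n)\gg n^{-d}\log n$. Improving on Brass [3], Zakharov [15] obtained $H_3(n)\ll n^{-4/3}$ and $H_d(n)\ll n^{-\log d+6}$. To our knowledge, it has been open for every $d\ge3$ whether $H_d(n)=n^{-d+o(1)}$. We answer this question in the negative for all $d\ge3$.

Random triangles were analysed by Grimmett and Janson [7]. For independent points in the plane with a suitable density $f$, they show that the number of triangles of area at most $\alpha n^{-3}$ is asymptotically Poisson with mean $\kappa\alpha$, where

$$(1.1)\qquad \kappa=\frac23\int f_L^3\,dL$$

and $f_L$ is the integral of $f$ along the line $L$. Their lower bound on $\kappa$ shows that no such density on the square makes $\kappa$ small. Their first-moment calculation shares two features with ours. It is a sum over hyperplanes of the $(d+1)$th power of the size of a section, and in this form it makes sense for laws carried by a lattice. In addition, it involves only the joint law of $d+1$ points, so that any further dependence between the points is at our disposal.

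The results are stated in Section 2, where the main theorem is accompanied by two ingredients. Section 3 contains the lattice version of (1.1). The ingredients are proved in Sections 4 and 5, and are combined in Section 6.

Our gain in the exponent is small, and the true order of $H_d(n)$ remains unknown. We do not treat simplices of lower dimension, or convex hulls of more than $d+1$ points.

The closest earlier work is [12], from which we borrow several ideas. Points are represented there by integer vectors, and are given labels in a finite field. The norm of a Vandermonde determinant is written as a sum of determinants, and is used to forbid small determinants when the labels are distinct. The residues are randomized by a special linear matrix, their degeneracy is controlled by a moment bound, integer matrices are counted through normal vectors, and a second modulus is used against short linear relations. Sections 3 and 4 follow this plan in general dimension, with the Chinese remainder theorem in place of the digit expansions of [12].

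One step of [12] fails beyond the plane, namely independent sampling. Vectors satisfying the required congruences have a small sumset, so that four independent ones form a parallelogram far too often. By the Cauchy–Schwarz inequality, no further restriction on their common law can prevent this (see the end of Section 4). We therefore use a $(d+1)$-wise independent family which, with probability at least $\frac12$, contains no short relation at all. For this family to be large enough, we need codes of distance $d+2$ over large alphabets which beat the Gilbert–Varshamov bound by a power. Such codes were found by Yekhanin and Dumer [14].

## 2. Notation and results

Fix $d\ge3$, and set $D=d+1$. Let $m$ be the least prime exceeding $\max\{(d-1)!,D\}$, and let

$$k=(2D+1)\,2^d\,D!.$$

Constants implicit in $\ll$, $\gg$, $\asymp$ depend only on $d$. We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ for the largest absolute value of an entry of a vector or matrix. Here is the main theorem.

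**Theorem 2.1.** *Let $d\ge3$ and $0<\eta<1/(2dD^2km)$. For all sufficiently large $n$,*

$$H_d(n)\ge n^{-d+\eta}.$$

*In particular, one may take $\eta=(4d)^{-2d}$ for every $d\geq 3$, and $\eta=10^{-6}$ for $d=3$.*

We shall work in homogeneous coordinates. For a positive integer $q$, let

$$Q=\mathbb Z^D\cap\big([q,2q)\times[0,q)^d\big).$$

The vector $\mathbf u=(u^0,\dots,u^d)\in Q$ represents the point $(u^1,\dots,u^d)/u^0$ of $[0,1]^d$. If the matrix $U$ has columns $\mathbf u_1,\dots,\mathbf u_D\in Q$, then the corresponding simplex has volume

$$(2.1)\qquad \frac{|\det U|}{d!\,u_1^0\cdots u_D^0}\ge\frac{|\det U|}{d!\,(2q)^D}.$$

Let $h$ be a positive integer. A $D\times D$ integer matrix $U$ is said to have an *$h$-relation* if there is a non-zero $\mathbf a\in\mathbb Z^D$ with $\|\mathbf a\|\le h$ and $\|U\mathbf a\|\le h$. The first ingredient is a random sequence of residue classes in which small determinants are rare, apart from those of matrices with an $h$-relation.

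**Theorem 2.2.** *For every sufficiently large prime $r$, there exist an integer $h\asymp r^{kD^2}$ and an exchangeable sequence $\mathbf Z_1,\mathbf Z_2,\dots$ of random elements of $(\mathbb Z/h\mathbb Z)^D$ with the following property. Let $q\ge h^D$, and let $\mathcal B$ be the set of $D\times D$ matrices $U$, with columns in $Q$, which satisfy $|\det U|\le h/(2r)$ and have no $h$-relation. Then*

$$(2.2)\qquad \sum_{U\in\mathcal B}\mathbb P\big(U\equiv(\mathbf Z_1,\dots,\mathbf Z_D)\bmod h\big)\ll\Big(\frac qh\Big)^{D^2}\frac{h}{r^3q^D}\,(\log q)^{kD+1}.$$

To interpret (2.2), note that each residue class contains about $(q/h)^{D^2}$ matrices with columns in $Q$, and that the bound on $|\det U|$ corresponds to a volume $\beta\asymp h/(rq^D)$. Up to logarithms, a random lift of $(\mathbf Z_1,\dots,\mathbf Z_D)$ thus lies in $\mathcal B$ with probability at most $\beta r^{-2}$. The factor $r^{-2}$ is the source of our gain.

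The second ingredient disposes of the $h$-relations.

**Theorem 2.3.** *There exists $\sigma=\sigma(d)$ such that the following holds. For every sufficiently large integer $h$, there are a prime $q\ge h^D$ and an integer $N$ satisfying*

$$(2.3)\qquad q\asymp h^\sigma,\qquad N\asymp h^{4dm},\qquad N^d\gg q^Dh^{dD},$$

*and random vectors $\mathbf u_1,\dots,\mathbf u_N$ such that:*

(a) *any $D$ of them are independent and uniformly distributed on $Q$, and*

(b) *with probability at least $\frac12$, no matrix $(\mathbf u_{i_1},\dots,\mathbf u_{i_D})$ with distinct indices has an $h$-relation.*

These theorems are proved in Sections 4–6. Theorem 2.1 may also be expressed in terms of matrices.

**Corollary 2.4.** *Let $\eta$ be as in Theorem 2.1. For all large $n$, there is a $D\times n$ real matrix with columns of unit length, each of whose $D\times D$ submatrices has absolute determinant and least singular value at least $n^{-d+\eta}$.*

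To see this, apply Theorem 2.1 with a slightly larger $\eta$, and take as columns the vectors $(1,\mathbf x)/|(1,\mathbf x)|$. Each absolute determinant is at least $d!\,D^{-D/2}$ times the corresponding volume, and no singular value of a $D\times D$ submatrix exceeds $\sqrt D$.

## 3. Generalities

This section contains the lattice-point estimates which we shall need. The determinant $\det L$ of a lattice $L$ is its covolume within its linear span.

**Lemma 3.1.** *Let $L\subseteq\mathbb R^D$ be a lattice of rank $s\geq 1$ containing $s$ linearly independent vectors of length at most $R$. Every translate of $L$ has $\ll R^s/\det L$ points of length at most $R$.*

*Proof.* The given vectors generate a sublattice $L_0$, with a fundamental parallelepiped of diameter at most $sR$. Attach this parallelepiped to each point of length at most $R$ in a translate of $L_0$. A comparison of $s$-dimensional volumes shows that there are $\ll R^s/\det L_0$ such points. Now sum over the $\det L_0/\det L$ cosets of $L_0$ in $L$. $\square$

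The next lemma is a weak form of a theorem of Katznelson [9].

**Lemma 3.2.** *Let $X\ge2$ and $0\le s\le D$. The number of $D\times D$ integer matrices $U$ of rank $s$ with $\|U\|\le X$ is $\ll X^{sD}(\log X)^s$.*

*Proof.* We may assume $s\ge1$. Let $L$ be the lattice of integer points in the column space of $U$, and let $\mathbf v_1,\dots,\mathbf v_s$ be independent vectors attaining its successive minima. They have length at most $DX$, and they determine $L$. By Minkowski's second theorem, $\det L\gg\prod_i|\mathbf v_i|$. By Lemma 3.1, the number of matrices giving rise to $L$ is $\ll(X^s/\prod_i|\mathbf v_i|)^D$. The claim follows, since the sum of $|\mathbf v|^{-D}$ over integer vectors with $0<|\mathbf v|\le DX$ is $\ll\log X$. $\square$

We come now to the counterpart of (1.1), which appears as (3.1) below. Zero and non-zero determinants are treated together.

**Theorem 3.3.** *Let $\Lambda$ be a lattice with $h\mathbb Z^D\subseteq\Lambda\subseteq\mathbb Z^D$, having index $I$ in $\mathbb Z^D$. Let $X\ge2$ and $|t|\le h$. The number of $D\times D$ matrices $U$ of rank at least $d$, with rows in $\Lambda$, with $\|U\|\le X$ and $\det U=t$, and having no $h$-relation, is*

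$$\ll X^{dD}I^{-d}\log X.$$

*Proof.* At the cost of a factor $D$ and a possible change in the sign of $t$, we may assume that the first $d$ rows are independent. Let $\mathbf a$ be a primitive integer vector orthogonal to them, and let $\mathbf v$ be the last row. The cofactors of the last row form a vector $b\mathbf a$, where $b$ is a non-zero integer. Hence $|\mathbf a|\ll X^d$ and $t=b\,(\mathbf a\cdot\mathbf v)$. In particular $\|U\mathbf a\|=|\mathbf a\cdot\mathbf v|\le h$. Since there is no $h$-relation, $\|\mathbf a\|>h$.

Write $\mathbf a\cdot\Lambda=e\mathbb Z$ with $e\ge1$. Since $\mathbf a$ is primitive and $h\mathbb Z^D\subseteq\Lambda$, the integer $e$ divides $h$. Thus $\mathbf w=\mathbf a/e$ lies in the dual lattice $\Lambda^*$ and satisfies $1<|\mathbf w|\ll X^d$. Let $L=\Lambda\cap\mathbf w^\perp$. The lattice $\Lambda$ consists of translates of $L$ lying in parallel hyperplanes at spacing $1/|\mathbf w|$, whence $\det L=I|\mathbf w|$.

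Fix a vector $\mathbf w$ which arises in this way. The first $d$ rows are independent vectors of $L$ with length at most $DX$. Once they are chosen, the value of $\mathbf a\cdot\mathbf v$ is prescribed, and this confines $\mathbf v$ to one translate of $L$. By Lemma 3.1, each of the $D$ rows may be chosen in $\ll X^d/(I|\mathbf w|)$ ways. The required number is therefore at most a constant multiple of

$$(3.1)\qquad \sum_{\mathbf w\in\Lambda^*:\ 1<|\mathbf w|\ll X^d}\left(\frac{X^d}{I|\mathbf w|}\right)^D.$$

Now $\Lambda^*$ is a union of $I$ translates of $\mathbb Z^D$, and so has $\ll IR^D$ points of length at most $R$, for $R\ge1$. Each dyadic range of $|\mathbf w|$ contributes $\ll X^{dD}I^{1-D}$ to (3.1), and there are $\ll\log X$ ranges. $\square$

## 4. Proof of Theorem 2.2

We describe the construction and state three lemmas, deduce the theorem from them, and then prove the lemmas. Let $r>2D$ be a large prime.

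**Lemma 4.1.** *There exist maps $F_1,\dots,F_k:\mathbb F_{r^3}\to\mathbb F_r^D$ such that*

$$\sum_{j=1}^k\det\big(F_j(\xi_1),\dots,F_j(\xi_D)\big)\ne0$$

*whenever $\xi_1,\dots,\xi_D$ are distinct.*

Set $Y=r^D$ and $B=2kD!\,Y^D$. By Bertrand's postulate, we may choose primes $\ell_j\in(2^{j-1}B,2^jB]$ for $1\le j\le k$. Let

$$h=\ell_1\ell_2\cdots\ell_k,\qquad h_j=h/\ell_j.$$

Then $\ell_j\asymp Y^D=r^{D^2}$ and $h\asymp r^{kD^2}$. We divide the first coordinate of $F_j$ by $h_j$ in $\mathbb F_r$, without changing notation, so that

$$(4.1)\qquad \sum_{j=1}^kh_j\det\big(F_j(\xi_1),\dots,F_j(\xi_D)\big)\ne0\quad\text{for distinct }\xi_1,\dots,\xi_D.$$

Let the *labels* $\xi_1,\xi_2,\dots$ be independent and uniform on $\mathbb F_{r^3}$. Given the labels, choose independent vectors $\mathbf c_{ij}$, for $i\ge1$ and $1\le j\le k$, with $\mathbf c_{ij}$ uniform on

$$\big\{\mathbf c\in\{0,1,\dots,Y-1\}^D:\ \mathbf c\equiv F_j(\xi_i)\bmod r\big\}.$$

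Independently of these choices and of one another, let $g_1,\dots,g_k$ be random matrices, with $g_j$ uniform among the $D\times D$ matrices over $\mathbb F_{\ell_j}$ whose determinant is the non-zero element $r^{-1}h_j$. Define $\mathbf Z_i$ modulo $h$ by

$$\mathbf Z_i\equiv g_j\mathbf c_{ij}\pmod{\ell_j},\qquad 1\le j\le k.$$

Given the $g_j$, the $\mathbf Z_i$ are independent and identically distributed. They are therefore exchangeable.

Write $Z=(\mathbf Z_1,\dots,\mathbf Z_D)$ and $C_j=(\mathbf c_{1j},\dots,\mathbf c_{Dj})$. Every minor of $C_j$ has absolute value at most $D!\,Y^D<\ell_j$. Thus $C_j$ has the same rank over $\mathbb Q$ as over $\mathbb F_{\ell_j}$, and we denote this rank by $D-\nu_j$. Let $E$ be the event that two of $\xi_1,\dots,\xi_D$ are equal, so that

$$(4.2)\qquad \mathbb P(E)\le\binom D2r^{-3}.$$

**Lemma 4.2.** *If an integer matrix $U$ satisfies $U\equiv Z\bmod h$ and $|\det U|\le h/(2r)$, then $r\det U=\sum_jh_j\det C_j$, and $E$ occurs.*

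**Lemma 4.3.** *For all values of the labels,*

$$\mathbb E\Big(\prod_{j=1}^k\ell_j^{\max\{1,\nu_j\}}\ \Big|\ \xi_1,\dots,\xi_D\Big)\ll h(\log r)^{kD}.$$

*Proof of Theorem 2.2.* By Lemma 3.2, the number of matrices in $\mathcal B$ of rank less than $d$ is $\ll q^{D^2-2D}(\log q)^D$. Since $q^D\ge h^{D^2}$ and $h\ge r^3$, their contribution is within the bound (2.2).

Let $\mathcal B'$ be the set of remaining matrices. Let $\mathcal F$ be the $\sigma$-field generated by $\xi_1,\dots,\xi_D$ and $C_1,\dots,C_k$, and write $P(U)=\mathbb P(U\equiv Z\bmod h\mid\mathcal F)$. We bound first the size of $P(U)$, and then the number of $U$ for which it is positive.

The congruence $U\equiv Z\bmod h$ requires that $g_jC_j\equiv U\bmod\ell_j$ for each $j$. If $\nu_j=0$, this determines $g_j$, and has probability $\ll\ell_j^{1-D^2}$. If $\nu_j\ge1$, it prescribes the images under $g_j$ of $D-\nu_j$ independent vectors. The group $\mathrm{SL}_D(\mathbb F_{\ell_j})$ is transitive on independent $(D-\nu_j)$-tuples, of which there are $\gg\ell_j^{D(D-\nu_j)}$, so the probability is $\ll\ell_j^{D\nu_j-D^2}$. Therefore

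$$(4.3)\qquad P(U)\ll h^{-D^2}\prod_j\ell_j^{\max\{1,D\nu_j\}}.$$

Suppose that $U\in\mathcal B'$ and $P(U)>0$. By Lemma 4.2, $E$ occurs, and $\det U$ equals a number $t$ determined by $\mathcal F$, with $|t|\le h$. Furthermore, the rows of $U$ lie in

$$\Lambda=\{\mathbf v\in\mathbb Z^D:\ \mathbf v\bmod\ell_j\text{ is in the row space of }C_j\bmod \ell_j\text{, for every }j\}.$$

This lattice contains $h\mathbb Z^D$, and has index $I=\prod_j\ell_j^{\nu_j}$ by the Chinese remainder theorem. By Theorem 3.3 with $X=2q$, there are $\ll q^{dD}I^{-d}\log q$ such matrices $U$. Since $\max\{1,D\nu\}-d\nu=\max\{1,\nu\}$ for integers $\nu\ge0$, we obtain from (4.3) that

$$\sum_{U\in\mathcal B'}P(U)\ll 1_E\,q^{dD}h^{-D^2}(\log q)\prod_j\ell_j^{\max\{1,\nu_j\}}.$$

Take expectations, conditioning first on the labels, and apply Lemma 4.3 and (4.2). As $dD=D^2-D$, this yields (2.2). $\square$

*Proof of Lemma 4.1.* Rows are indexed by $0\le a\le d$, and columns by $1\le i\le D$. Let $V=\det(\xi_i^a)$. Its norm $W=V\cdot V^r\cdot V^{r^2}$ lies in $\mathbb F_r$, and is non-zero when the $\xi_i$ are distinct. We shall write $W$ as a sum of the required form.

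On expanding both determinants, we find that

$$V^rV^{r^2}=\det(\xi_i^{ar})\det(\xi_i^{ar^2})=\sum_\pi\operatorname{sgn}(\pi)\operatorname{per}\big(\xi_i^{ar+\pi(a)r^2}\big),$$

where $\pi$ runs over the permutations of $\{0,\dots,d\}$. The permanent satisfies the polarization identity (see [6])

$$\operatorname{per}(b_{ai})=2^{-d}\sum_{\epsilon}\Big(\prod_a\epsilon_a\Big)\prod_i\Big(\sum_a\epsilon_ab_{ai}\Big),$$

the sum being over $\epsilon\in\{-1,1\}^D$ with $\epsilon_0=1$. Thus $V^rV^{r^2}$ is a linear combination of $2^dD!$ products $\prod_i\gamma(\xi_i)$, for certain functions $\gamma:\mathbb F_{r^3}\to\mathbb F_{r^3}$. We have $V\prod_i\gamma(\xi_i)=\det(\gamma(\xi_i)\xi_i^a)$, and a constant coefficient may be absorbed into the first row. Hence

$$(4.4)\qquad W=\sum_\Phi\det\big(\Phi(\xi_1),\dots,\Phi(\xi_D)\big)$$

for a list of $2^dD!$ maps $\Phi:\mathbb F_{r^3}\to\mathbb F_{r^3}^D$.

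It remains to descend to $\mathbb F_r$. Write $\mathbb F_{r^3}=\mathbb F_r(\theta)$ and $\Phi=\Phi^{(0)}+\theta\Phi^{(1)}+\theta^2\Phi^{(2)}$, where the $\Phi^{(l)}$ take values in $\mathbb F_r^D$. Put $\Phi_y=\Phi^{(0)}+y\Phi^{(1)}+y^2\Phi^{(2)}$. The determinant of $(\Phi_y(\xi_1),\dots,\Phi_y(\xi_D))$ is a polynomial in $y$ of degree at most $2D$. By Lagrange interpolation, there are $\lambda_0,\dots,\lambda_{2D}\in\mathbb F_{r^3}$, not depending on the $\xi_i$, such that (4.4) becomes

$$W=\sum_\Phi\sum_{y=0}^{2D}\lambda_y\det\big(\Phi_y(\xi_1),\dots,\Phi_y(\xi_D)\big).$$

Both $W$ and these $k$ determinants lie in $\mathbb F_r$. Apply an $\mathbb F_r$-linear map $\mathbb F_{r^3}\to\mathbb F_r$ which fixes $1$, and absorb the images of the $\lambda_y$ into the first rows. $\square$

*Proof of Lemma 4.2.* Modulo $\ell_j$, we have

$$r\det U\equiv r\det g_j\det C_j\equiv h_j\det C_j\equiv\sum_lh_l\det C_l.$$

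The two outer expressions are thus congruent modulo $h$. The first has absolute value at most $h/2$, and the last has absolute value less than $k(h/B)D!\,Y^D=h/2$. They are therefore equal. It follows that $r$ divides $\sum_jh_j\det C_j$, and (4.1) shows that the labels are not distinct. $\square$

*Proof of Lemma 4.3.* Given the labels, the $C_j$ are independent, and each is uniform on a set of $(Y/r)^{D^2}$ integer matrices with entries in $[0,Y)$. By Lemma 3.2, the conditional probability that $\nu_j=\nu$ is $\ll r^{D^2}Y^{-D\nu}(\log r)^D$. Since $\ell_j\asymp Y^D=r^{D^2}$, the conditional mean of $\ell_j^{\max\{1,\nu_j\}}$ is

$$\ll\ell_j+\sum_{\nu=1}^D\ell_j^\nu\,r^{D^2}Y^{-D\nu}(\log r)^D\ll\ell_j(\log r)^D.$$

Take the product over $j$. $\square$

We remark that the $h$-relations cannot be ignored. Let $d=3$, fix the $g_j$, and let $\mathbf u_1,\dots,\mathbf u_4\in Q$ be independent, with any common law supported on lifts of possible values of $\mathbf Z_1$. The sum $\mathbf u_1+\mathbf u_2$ lies in one of at most $(2Y)^{kD}\ll h$ residue classes, and so takes $\ll h(q/h)^4$ values. By the Cauchy–Schwarz inequality,

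$$\mathbb P(\mathbf u_1+\mathbf u_2=\mathbf u_3+\mathbf u_4)\gg h^3q^{-4}.$$

This is far larger than the quantity $hr^{-3}q^{-4}$ appearing in (2.2), and it is for this reason that Theorem 2.3 is needed.

## 5. Proof of Theorem 2.3

Let $M=(d-1)m+\lceil m/d\rceil$. Since $d\ge3$ and $m\ge d+2$, we have $M\ge(d-1)(d+2)+2=dD$, and $dm-M=m-\lceil m/d\rceil\ge m/2$. Consequently,

$$(5.1)\qquad 4d(dm-M)\ge2dm\ge2M+m\ge M+dD+D+1.$$

The following lemma is due to Yekhanin and Dumer [14, Thm 5], and we include their argument for completeness. Its essential feature for us is that $M<dm$.

**Lemma 5.1.** *For every prime $p>d$, there are $p^m$ vectors in $\{1\}\times\mathbb F_p^M$ any $D$ of which are linearly independent over $\mathbb F_p$.*

*Proof.* Embed $\mathbb F_{p^m}$ in $(\mathbb F_{p^d})^{\lceil m/d\rceil}$ as a vector space over $\mathbb F_p$, and take the norm to $\mathbb F_p$ of each coordinate. This defines a map $\mathcal N:\mathbb F_{p^m}\to\mathbb F_p^{\lceil m/d\rceil}$ which is given by homogeneous polynomials of degree $d$, and which vanishes only at $0$. Identifying $\mathbb F_{p^m}$ with $\mathbb F_p^m$, let

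$$\mathbf s(x)=\big(1,x,x^2,\dots,x^{d-1},\mathcal N(x)\big)\in\{1\}\times\mathbb F_p^M.$$

Suppose that $\sum_{i=1}^Da_i\mathbf s(x_i)=0$, with the $x_i$ distinct and the $a_i\in\mathbb F_p$ not all zero. Since $d\times d$ Vandermonde matrices are non-singular, every $a_i$ is non-zero. Put $\theta_i=(x_i-x_1)/(x_2-x_1)$. By the binomial theorem,

$$(5.2)\qquad \sum_{i=1}^Da_i\theta_i^j=0,\qquad 0\le j\le d-1.$$

Thus $(\theta_3,\dots,\theta_D)$ and its conjugates over $\mathbb F_p$ solve the system

$$a_2+\sum_{i=3}^Da_iy_i^j=0,\qquad 1\le j\le d-1.$$

At each of these solutions the coordinates are distinct, so the Jacobian matrix $(ja_iy_i^{j-1})$ is non-singular and the solution is isolated. By Bézout's inequality (see [5, Ch. 12]), there are at most $(d-1)!<m$ isolated solutions. The number of conjugates divides the prime $m$, and hence equals $1$. That is, every $\theta_i$ lies in $\mathbb F_p$.

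For $\theta\in\mathbb F_p$, the vector $\mathcal N(x_1+\theta(x_2-x_1))$ is a polynomial in $\theta$ of degree $d$, with leading coefficient $\mathcal N(x_2-x_1)\ne0$. By (5.2),

$$0=\sum_ia_i\mathcal N(x_i)=\mathcal N(x_2-x_1)\sum_ia_i\theta_i^d.$$

So (5.2) holds also for $j=d$. The $\theta_i$ being distinct, all the $a_i$ vanish, a contradiction. $\square$

*Proof of Theorem 2.3.* Choose a prime $p\in(h^{4d},2h^{4d}]$, and let $N=p^m$. Choose a prime $q\in(q_0,2q_0]$, where

$$q_0^D=2\,(3Dh)\,(3Dhp)^M(3h)^D.$$

Then $q^D\asymp h^{M+D+1}p^M$, so that $q\asymp h^\sigma$ with $\sigma=(M+D+1+4dM)/D$. By (5.1),

$$N^d=p^Mp^{dm-M}\ge p^Mh^{M+D+1}h^{dD}\gg q^Dh^{dD},$$

and (2.3) is proved. Since $M\ge dD$, we have also that $q\ge(hp)^d$. Hence $q\ge h^D$, and $q>D!\,p^d$ for large $h$.

Regard the vectors of Lemma 5.1 as integer vectors $\mathbf s_1,\dots,\mathbf s_N\in\{1\}\times\{0,\dots,p-1\}^M$. The matrix formed by any $D$ of them has a $D\times D$ minor which is non-zero modulo $p$, and this minor may be chosen to include the row of ones. It is a non-zero integer of absolute value at most $D!\,p^d<q$. Thus any $D$ of the $\mathbf s_i$ are linearly independent modulo $q$.

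We now use the standard passage from linear to stochastic independence, see [1], [8]. Let $G$ be a uniformly random $D\times(M+1)$ matrix over $\mathbb F_q$, and let $\mathbf u_i$ be the unique element of $Q$ congruent to $G\mathbf s_i$ modulo $q$. The images under $G$ of linearly independent vectors are independent and uniform, and (a) follows.

Suppose that $(\mathbf u_{i_1},\dots,\mathbf u_{i_D})$ has an $h$-relation, say $\sum_la_l\mathbf u_{i_l}=\mathbf b$, and put $\mathbf z=\sum_la_l\mathbf s_{i_l}$. Then $G\mathbf z\equiv\mathbf b\bmod q$. Since $0<\|\mathbf a\|\le h<q$, the vector $\mathbf z$ is non-zero modulo $q$. Its first coordinate has absolute value at most $Dh$, and its other coordinates at most $Dhp$, while $\|\mathbf b\|\le h$. There are at most $q_0^D/2$ pairs $(\mathbf z,\mathbf b)$ with these properties, and each satisfies $G\mathbf z\equiv\mathbf b$ with probability $q^{-D}$. Part (b) follows by the union bound. $\square$

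## 6. Proof of Theorem 2.1

Fix $\epsilon\in(0,1)$ such that

$$\eta'=\frac{2-\epsilon}{4dD^2km}>\eta.$$

Let $r$ be a large prime; limits are taken as $r\to\infty$. Let $h$ and $(\mathbf Z_i)$ be given by Theorem 2.2. For this $h$, let $q$, $N$, and $(\mathbf u_i)$ be given by Theorem 2.3, the two random families being independent. Note that $\log q\ll\log r$. Set

$$n_r=\Big\lfloor\big(q^Dr^{3-\epsilon}/h\big)^{1/d}\Big\rfloor,\qquad N'=3n_rh^D.$$

By (2.3), $(N'/N)^d\ll r^3/h\to0$, so that $N'\le N$ for large $r$. Call an index $i\le N'$ *accepted* if $\mathbf u_i\equiv\mathbf Z_i\bmod h$.

Let $A$ be the number of accepted indices. Given the $\mathbf Z_i$, the acceptance events are pairwise independent by Theorem 2.3(a), and each has probability $(1+\mathrm O(h/q))h^{-D}$. Thus, uniformly in the $\mathbf Z_i$, the conditional mean of $A$ is $(3+\mathrm o(1))n_r$, and its conditional variance is no larger. By Chebyshev's inequality,

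$$(6.1)\qquad \mathbb P(A<2n_r)\to0.$$

Let $T$ be the number of sets of accepted indices $i_1<\dots<i_D$ with $(\mathbf u_{i_1},\dots,\mathbf u_{i_D})\in\mathcal B$. By Theorem 2.3(a), exchangeability, and (2.2),

$$\begin{aligned}\mathbb E(T)&=\binom{N'}Dq^{-D^2}\sum_{U\in\mathcal B}\mathbb P\big(U\equiv(\mathbf Z_1,\dots,\mathbf Z_D)\bmod h\big)\\&\ll n_r^D\,\frac h{r^3q^D}(\log r)^{kD+1}\le n_r\,r^{-\epsilon}(\log r)^{kD+1}.\end{aligned}$$

By Markov's inequality,

$$(6.2)\qquad \mathbb P(T>n_r)\to0.$$

By (6.1), (6.2), and Theorem 2.3(b), there is for large $r$ an outcome in which $A\ge2n_r$, $T\le n_r$, and no $D$ of the $\mathbf u_i$ have an $h$-relation. Delete one index from each set counted by $T$. At least $n_r$ accepted indices remain, and any $D$ of them give a matrix $U$ with $|\det U|>h/(2r)$. In particular, they represent distinct points of the cube. By (2.1),

$$H_d(n_r)\gg\frac h{rq^D}\gg r^{2-\epsilon}n_r^{-d}.$$

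Since $n_r\le N\ll r^{4dD^2km}$, we deduce that

$$(6.3)\qquad H_d(n_r)\gg n_r^{-d+\eta'}.$$

We pass next to general $n$. We have that $n_r\asymp r^\gamma$, where $\gamma=\big(kD^2(\sigma D-1)+3-\epsilon\big)/d>0$. By Bertrand's postulate, for every large $n$ there is a prime $r$ with $n\le n_r\ll n$. As $H_d$ is non-increasing, (6.3) gives $H_d(n)\gg n^{-d+\eta'}$, and hence $H_d(n)\ge n^{-d+\eta}$ for all large $n$.

It remains to check the numerical values. For $d=3$, we have $m=5$ and $k=1728$, so that $2dD^2km=829440<10^6$. For $d\ge4$, Bertrand's postulate gives $m\le2(d-1)!$. In all cases $m\le\frac52(d-1)!$, and so

$$2dD^2km\le5D(2D+1)2^d(D!)^2.$$

The right side is less than $(4d)^{2d}$ when $d=3$. When $d$ increases by $1$, it grows by a factor at most $4(d+2)^2$, whereas $(4d)^{2d}$ grows by a factor at least $16(d+1)^2$. Thus $\eta=(4d)^{-2d}$ is admissible for every $d\ge3$. $\square$
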